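\documentclass[a4paper,12pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{constr}{Construction}
\newtheorem{defi}[thm]{Definition}

\newcommand{\cov}{\mathrm{cov}}
\newcommand{\COV}{\mathrm{COV}}

\title{Covering complete partite graphs and hypergraphs\\
by monochromatic components: exact values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An edge coloring is {\bf spanning} if each color in use appears at each
vertex. For $r\ge3$, results of Gy\'arf\'as and Kir\'aly and of Hawranick and
Luo give the number of monochromatic components needed to cover a complete
$r$-uniform $(r,\ell)$-partite hypergraph with a spanning $k$-coloring. We
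determine this number in the remaining uniformity, $r=2$, for all large $k$.

\medskip
\noindent{\em For every sufficiently large $k$, some spanning $k$-coloring of
a complete bipartite graph requires $2k-1$ monochromatic components, and some
spanning $k$-coloring of a complete graph requires $k$.}
\medskip

Both values are the largest possible. The first disproves the 1977 conjecture
of Gy\'arf\'as and Lehel that $2k-2$ components suffice. The second shows that
Ryser's conjecture, recently disproved for certain $k$ with $k-1$ a prime
power, fails for every large $k$. A simpler bipartite example requires $2k-4$
components for every $k\ge3$, which proves a conjecture of Kir\'aly.

For $r\ge3$ we solve the problem with an arbitrary number of classes. The
answer is $1+\lfloor\frac{k-r+\ell-1}{\ell}\rfloor$ for spanning colorings
(where $k\ge r-\ell+1$) and $\lceil k/\ell\rceil$ for arbitrary colorings.
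\end{abstract}

\section{Introduction}

A {\bf monochromatic component} of an edge-colored hypergraph $H$ is the vertex
set of a connected component of the hypergraph formed on $V(H)$ by the edges of
one color. Single vertices are allowed, so the components of each color
partition $V(H)$. We write $c(H)$ for the least number of monochromatic
components whose union is $V(H)$. A $k$-coloring takes its colors from
$[k]=\{1,\dots,k\}$, and it is {\bf spanning} if each color in use appears at
each vertex.

Let $1\le\ell\le r\le R\ell$. A {\bf complete $r$-uniform $(R,\ell)$-partite}
hypergraph has $R$ nonempty vertex classes, and its edges are the $r$-sets with
at most $\ell$ vertices in each class. We always assume that there is at least
one edge. Following Gy\'arf\'as and Kir\'aly \cite{GK}, let $\cov(r,R,\ell,k)$
be the maximum of $c(H)$ over spanning $k$-colorings of such hypergraphs, and
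let $\COV(r,R,\ell,k)$ be the maximum over all $k$-colorings. For $R=r$ we write
$\cov(r,\ell,k)$ and $\COV(r,\ell,k)$. The main theorem of \cite{GK} is the
formula
\begin{equation}\label{formula}
\cov(r,\ell,k)=1+\Bigl\lfloor\frac{k-r+\ell-1}{\ell}\Bigr\rfloor
\qquad(r\ge3,\ k\ge r-\ell+1),
\end{equation}
apart from the case $\ell=1$, $k\ge2r$, which was settled by Hawranick and Luo
\cite{HL}. The case $\ell=r$ goes back to Kir\'aly \cite{KI}. Three directions
are left open in \cite{GK}: graphs, non-spanning colorings, and $R\ne r$.

For graphs there are two old problems. If $r=\ell=2$, the host is a complete
graph, and the at most $k$ nontrivial components through one vertex cover it.
The assertion that $k-1$ components suffice is equivalent \cite{GY} to the
intersecting case of Ryser's conjecture \cite{HE}. Two recent preprints of
OpenAI \cite{OA1,OA2} disprove it by modifying affine planes. They treat
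$k=q+1$, where $q$ is a large prime or a suitable prime power. The best
lower bound we know of that holds for all large $k$ is $k-4$, due to Haxell and
Scott \cite{HS}.

If $r=R=2$ and $\ell=1$, the host is a complete bipartite graph, and the at most
$2k-1$ nontrivial components through the ends of one edge cover it.
Gy\'arf\'as and Lehel conjectured in 1977 that $2k-2$ suffice. This is true for
$2\le k\le5$, and a non-spanning coloring of Gy\'arf\'as requires $2k-2$; see
\cite{CFGLT}. Kir\'aly conjectured in \cite{GK} that
$\cov(2,1,k)\ge2k-4\sqrt k$. Hawranick and Luo \cite{HL} record the lower bound
$k$, prove that it is exact for $k=2,3$, and ask for the value for $k\ge4$.

We show that in both problems the trivial upper bound is the truth:
\[
\cov(2,1,k)=2k-1\quad\text{and}\quad\cov(2,2,k)=k
\qquad\text{for all sufficiently large }k.
\]

We work in the usual dual form. A hypergraph is {\em $k$-partite} if its
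vertices are divided into $k$ parts and each edge has exactly one vertex in
each part. The index of the part is the {\em color} of a vertex. A {\em
transversal} is a vertex set meeting all edges, and $\tau$ denotes the minimum
size of a transversal. Two hypergraphs are {\em cross-intersecting} if each
edge of one meets each edge of the other.

\begin{lemma}\label{dual}
Let $k\ge2$.
\begin{enumerate}[(a)]
\item If some intersecting $k$-partite hypergraph $F$ has $\tau(F)\ge k$, then
$\cov(2,2,k)=k$.
\item Let $F_1,F_2$ be nonempty cross-intersecting $k$-partite hypergraphs with
the same parts. If neither has an isolated vertex, or if
$\tau(F_1\cup F_2)\ge2k-1$, then $\cov(2,1,k)\ge\tau(F_1\cup F_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take the complete graph whose vertices are the edges of $F$, and give
$ff'$ the color of a vertex of $f\cap f'$. The members of a component of color
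$c$ share their vertex of color $c$, so a cover needs at least $\tau(F)$
components. Every vertex sees all $k$ colors, since the nontrivial components
through it form a cover.

(b) Identify the colors with $\mathbb Z_k$, and take disjoint copies of
$F_1\times\mathbb Z_k$ and $F_2\times\mathbb Z_k$ as the classes. Join $(f,x)$
to $(f',y)$ in color $x+y$ if $f\cap f'$ has a vertex of this color, and
otherwise in the color of any vertex of $f\cap f'$. As before, a cover needs at
least $\tau(F_1\cup F_2)$ components. Under the first assumption the coloring is
spanning by its definition. Under the second it is spanning because an edge at
a vertex missing a color would yield a cover by $2k-2$ components.
\end{proof}

As a first application we prove Kir\'aly's conjecture by modifying the example
of Gy\'arf\'as mentioned above.

\begin{thm}\label{allk}
$\cov(2,1,k)\ge2k-4$ for every $k\ge3$.
\end{thm}

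\begin{proof}
Put $m=k-2$ and identify a vector $f\in[2k]^k$ with the edge
$\{(c,f(c)):c\in[k]\}$. Let $F_1$ consist of the constant vectors with values
$2,\dots,m$ and the vectors with at least $k-1$ ones. Let $F_2$ consist of the
vectors containing $1$ at least twice and each of $2,\dots,m$ at least once.
These hypergraphs are cross-intersecting and have no isolated vertices.

Suppose that $T$ is a transversal of both and $|T|<2k-4$. Let
$M_j=\{c:(c,j)\notin T\}$. For each $j\in[m]$ we have $M_j\ne[k]$, because $F_1$
contains the constant vector $j$. The $k-1$ sets $M_1,M_1,M_2,\dots,M_m$ have no
system of distinct representatives, since with a suitable value in the
remaining coordinate it would give an edge of $F_2$ avoiding $T$. By Hall's
theorem, for some $i\in[m]$ there are $i$ of the sets $M_1,\dots,M_m$ whose union
has at most $i$ elements. Hence
\[
|T|\ge i(k-i)+(m-i)=2k-4+(i-1)(m-i)\ge2k-4,
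\]
a contradiction. Lemma \ref{dual} finishes the proof.
\end{proof}

Section \ref{graphs} contains the two exact results for graphs (Theorems
\ref{bip} and \ref{ryser}). Both come from one small configuration built on a
cubic graph with eight vertices. The proofs use no finite geometry and are
independent of \cite{OA1,OA2}. In Section \ref{hyper} we extend \eqref{formula}
to every $R$ and determine $\COV(r,R,\ell,k)$ for $r\ge3$. The results are
collected in Theorem \ref{main}.

\section{Results for complete bipartite and complete graphs}\label{graphs}

A natural attempt at $2k-1$ is to let $F_1$ consist of $k$ disjoint edges, and
to let the edges of $F_2$ select one vertex from each of them, in distinct
colors. This fails because each part is a transversal of size $k$. We will
replace groups of $t$ disjoint edges by a hypergraph that has similar
transversal properties but far more than $t$ vertices in an average part.

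\subsection{Templates}

\begin{defi}
An {\bf $(s,t)$-template} is a pair $(A,B)$ of cross-intersecting hypergraphs
on a common vertex set $U$ such that
\begin{itemize}
\item $A$ is $s$-partite, with parts $U_1,\dots,U_s$, it has no isolated vertex,
and $\tau(A)=t$;
\item $B$ is $t$-uniform, $\tau(B)=s$, and each minimum transversal of $B$ has
exactly one vertex in each $U_x$.
\end{itemize}
Its {\bf width} is $|U|/(st)$. It is {\bf strong} if $|X\setminus S|\ge t-1$
for every transversal $X$ of $A$ and every minimum transversal $S$ of $B$.
\end{defi}

The hypergraph $B$ need not be partite. It has no isolated vertex: if $u$ were
isolated and $u\in a\in A$, then $a\setminus\{u\}$ would be a transversal of $B$
of size $s-1$. The {\em trivial} template has $A=\{[s]\}$ and the $s$ singletons
as edges of $B$. It is a strong $(s,1)$-template of width $1$. The key step is
to exceed width $1$.

\begin{constr}\label{base}
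Let $G$ be a simple cubic graph on $[8]$, let $P$ be the set of its $12$ edges,
and let $P_i$ be the set of the three edges at $i$. An {\em arc} is an ordered
pair $(i,j)$ with $ij\in P$. The ground set is the disjoint union of $P$, a set
$Z=\{z_1,\dots,z_8\}$, five-element sets $Y_1,\dots,Y_8$ and two-element sets
$W_1,\dots,W_8$. Let $B_0$ consist of the $17$ eight-element sets
\[
Z,\qquad Y_i\cup P_i,\qquad Y_i\cup W_i\cup\{z_i\}\qquad(i\in[8]).
\]
Let $A_0$ consist of the sets that meet $P$ and each member of $B_0$ exactly
once. Such a set contains one edge $ij$ of $G$, so it avoids $Y_i,Y_j$ and meets
every other $Y_l$. Its element in $Z$ is therefore $z_i$ or $z_j$. It follows
that the members of $A_0$ are precisely the sets
\begin{equation}\label{A0}
\{ij,\,z_i,\,w\}\cup\{y_l:l\ne i,j\},\qquad
(i,j)\text{ an arc},\quad w\in W_j,\quad y_l\in Y_l .
\end{equation}

Let $C_1,\dots,C_{35}$ list each member of $B_0$ twice and $P$ once. Put
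$U_x=C_x\times\{x\}$ and $U=U_1\cup\dots\cup U_{35}$, and let $\pi$ be the
projection of $U$ to the ground set. Set $A=\{\pi^{-1}(a):a\in A_0\}$, and let
$B$ consist of the subsets of $U$ that $\pi$ maps bijectively onto a member of
$B_0$.
\end{constr}

\begin{claim}\label{seven}
If $X$ is a transversal of $A_0$ and $a\in A_0$, then $|X\setminus a|\ge7$.
\end{claim}

\begin{proof}
Call $l$ {\em full} if $Y_l\subseteq X$. By \eqref{A0}, if $(i,j)$ is an arc
and no index outside $\{i,j\}$ is full, then
\begin{equation}\label{arc}
ij\in X\quad\text{or}\quad z_i\in X\quad\text{or}\quad W_j\subseteq X.
\end{equation}
If two indices are full, then $|X\setminus a|\ge4+4$.

Suppose that no index is full. Exactly four of the $24$ arcs $(i,j)$ have
$ij\in a$ or $z_i\in a$. For each of the other $20$, \eqref{arc} gives an
element of $X\setminus a$ in $\{ij,z_i\}\cup W_j$. An element serves at most
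three arcs, so $|X\setminus a|\ge7$.

Finally, let $l$ be the only full index, so that \eqref{arc} holds for all arcs
at $l$. Let $I$ be the set of neighbors $j$ of $l$ with $lj\notin X$. Then
$X\setminus a$ has at least $7-|I|$ elements in $Y_l\cup P_l$. If $z_l\notin X$,
the arcs $(l,j)$ give $W_j\subseteq X$ for all $j\in I$, which yields $|I|$
further elements of $X\setminus a$. If $z_l\in X$ and $W_l\not\subseteq X$, the
arcs $(j,l)$ give $z_j\in X$ for all $j\in I$. Then $|X\cap Z|\ge|I|+1$, and
again we have $|I|$ further elements. In the remaining case $X$ contains the
eight elements of $Y_l\cup W_l\cup\{z_l\}$, and only one of them is in $a$.
\end{proof}

\begin{lemma}\label{baselemma}
Construction \ref{base} gives a strong $(35,8)$-template of width $71/70$.
\end{lemma}

\begin{proof}
By construction $A$ is $35$-partite, $B$ is $8$-uniform, and they are
cross-intersecting. By \eqref{A0}, $A$ has no isolated vertex. Also
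$|U|=34\cdot8+12=284$, while $35\cdot8=280$.

Let $S$ be a transversal of $B$ with $|S|\le35$. Then
$S_0=\{v:\pi^{-1}(v)\subseteq S\}$ is a transversal of $B_0$, and
\[
35\ge|S|\ge|\pi^{-1}(S_0)|=2\sum_{b\in B_0}|S_0\cap b|+|S_0\cap P|.
\]
So $S_0$ meets each of the $17$ members of $B_0$ exactly once. It contains some
$z_i$, hence avoids $Y_i$, and hence meets $P_i$. Thus equality holds throughout,
$S_0\in A_0$, and $S=\pi^{-1}(S_0)$. This shows that the minimum transversals of
$B$ are exactly the edges of $A$.

If $X$ is a transversal of $A$, then $\pi(X)$ is a transversal of $A_0$, and
Claim \ref{seven} gives $|X\setminus\pi^{-1}(a)|\ge7$ for each $a\in A_0$. As $X$
also meets $\pi^{-1}(a)$, we get $|X|\ge8$. The edges of $B$ are transversals of
$A$, so $\tau(A)=8$.
\end{proof}

The standard composition of hypergraphs amplifies this small gain.

\begin{lemma}\label{wide}
There are strong templates of arbitrarily large width. There are also templates
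$(A,B)$ of arbitrarily large width in which $A$ is intersecting.
\end{lemma}

\begin{proof}
For hypergraphs $F$ on $U$ and $F'$ on $U'$, let $F[F']$ consist of the sets
$\bigcup_{u\in f}(\{u\}\times f_u)$ with $f\in F$ and all $f_u\in F'$. For
$X\subseteq U\times U'$ write $X_u=\{u':(u,u')\in X\}$. Then $X$ is a transversal
of $F[F']$ if and only if
\[
X^*=\{u:X_u\text{ is a transversal of }F'\}
\]
is a transversal of $F$. Hence $\tau(F[F'])=\tau(F)\tau(F')$, and the minimum
transversals are the sets $\bigcup_{u\in S^*}(\{u\}\times S_u)$, where $S^*$ and
the $S_u$ are minimum transversals of $F$ and $F'$, respectively.

Let $(A,B)$ and $(A',B')$ be strong templates with parameters $(s,t)$ and
$(s',t')$. By the above, $(A[A'],B[B'])$ is an $(ss',tt')$-template with parts
$U_x\times U'_y$, and the widths multiply. It is strong, because for a
transversal $X$ of $A[A']$ and a minimum transversal $S$ of $B[B']$,
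\begin{align*}
|X\setminus S|&\ge t'\,|X^*\setminus S^*|+(t'-1)|X^*\cap S^*|\\
&=(t'-1)|X^*|+|X^*\setminus S^*|\ge(t'-1)t+t-1=tt'-1.
\end{align*}
Starting from Lemma \ref{baselemma}, we obtain a strong $(35^m,8^m)$-template of
width $(71/70)^m$ for every $m\ge1$.

Now let $(A,B)$ be one of these, with parameters $s\ge t$. Take the edges of the
complete graph $K_{2t}$ as new vertices, and the $2t-1$ factors of a
$1$-factorization as new parts. Let $A^+$ consist of all unions of an edge of
$A$ and a full star of $K_{2t}$, and let $B^+$ be $B$ together with the $2t-1$
factors. Any two stars meet, so $A^+$ is intersecting. Each star meets each
factor, so $A^+$ and $B^+$ are cross-intersecting. A transversal of $A^+$ meets
all edges of $A$ or all stars, so $\tau(A^+)=t$. A minimum transversal of $B^+$
consists of a minimum transversal of $B$ and one element of each factor. Thus
$(A^+,B^+)$ is an $(s+2t-1,t)$-template, and its width is at least a third of
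the width of $(A,B)$.
\end{proof}

\subsection{Distributing the colors}

Fix an $(s,t)$-template $(A,B)$ of width at least $20$, and put
\[
\gamma=\frac1{5s},\qquad h=\lceil k^{2/3}\rceil .
\]
For the rest of Section \ref{graphs}, $k$ is sufficiently large. All asymptotic
estimates are for $k\to\infty$ and depend only on the template.

\begin{constr}\label{blow}
Let $N$ be a set of {\em nodes}. For each $j\in N$ take a map
$\varphi_j:[k]\to\{0,1,\dots,s\}$ for which the preimages of $1,\dots,s$ differ in
size by at most one. Put $L_j=\varphi_j^{-1}(0)$ and $k_j=k-|L_j|$. Our vertex
set is
\[
\Omega=\{(j,c,u):\ j\in N,\ c\in[k]\setminus L_j,\ u\in U_{\varphi_j(c)}\}.
\]
We call $(j,c,u)$ the {\em copy of $u$ at $j$ in color $c$}. For $a\in A$ let
$a^j$ be the set of all copies at $j$ of the vertices of $a$. It has exactly one
vertex of each color outside $L_j$.

A {\em piece at $j$} consists of one copy at $j$ of each vertex of some
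$b\in B$, in $t$ distinct colors. Every piece at $j$ meets every $a^j$. For
$J\subseteq N$ and $L\subseteq[k]$ with $|L|=t|J|$, a {\em $(J,L)$-selection} is
a union of pieces, one at each node of $J$, in which each color of $L$ occurs
exactly once.

We use two settings. In each of them certain pairs $(J,L)$ are called {\em
tasks}.
\begin{itemize}
\item {\em The bipartite setting.} Here $|N|=\lfloor k/t\rfloor$ and each $L_j$
is empty. The only task is $(N,[k])$.
\item {\em The tournament setting.} Here $N$ is the vertex set of a tournament
on $n=\lceil1.2\,k/t\rceil$ nodes, in which every out-neighborhood $N^+(j)$ has
size $n/2+o(n)$ and any two nodes have $n/4+o(n)$ common out-neighbors. (A random
tournament has these properties with probability tending to $1$.) We require
$|L_j|=t|N^+(j)|$, so $|L_j|=(0.6+o(1))k$ and $k_j=(0.4+o(1))k$. The tasks are the
pairs $(N^+(i),L_i)$ with $i\in N$.
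\end{itemize}
\end{constr}

\begin{lemma}\label{random}
In both settings the maps $\varphi_j$ can be chosen so that the following hold.
\begin{enumerate}[(a)]
\item Let $(J,L)$ be a task and $x\in[s]$. Each $j\in J$ has $\varphi_j(c)=x$ for
at least $\gamma k$ colors $c\in L$, and each $c\in L$ has $\varphi_j(c)=x$ for at
least $\gamma k/t$ nodes $j\in J$.
\item For every set $M$ of at least $h$ colors, all but at most $\log^2k$ of the
maps $\varphi_j$ take each value in their image at least $\gamma h$ times on $M$.
\item In the tournament setting, for each node $j$ and color $c$, at least $n/4$
in-neighbors $i$ of $j$ have $c\in L_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix the sizes of all preimages, and choose the maps independently and uniformly
subject to these sizes. We use the bound
$\Pr(\xi\le(1-\varepsilon)\mathbb E\xi)\le\exp(-\varepsilon^2\mathbb E\xi/2)$,
which holds if $\xi$ is hypergeometric or a sum of independent indicators
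\cite[Chapter 2]{JLR}.

In (a), the first count is hypergeometric once $L$ is given (note that $L$ does
not depend on $\varphi_j$), with mean at least $(0.24-o(1))k/s$. The second is a
sum of independent indicators with mean at least $(0.24-o(1))k/(st)$. The count
in (c) is such a sum with mean $(0.3+o(1))n$. So each of these $O(k^2)$
requirements fails with probability exponentially small in $k$.

For (b) it suffices to consider $|M|=h$. Every nonempty preimage has size at
least $(2-o(1))\gamma k$, so a given map is exceptional for a given $M$ with
probability at most $e^{-\eta h}$, for a constant $\eta>0$. With
$m=\lceil\log^2k\rceil$, the probability that (b) fails is at most
$k^h|N|^me^{-\eta hm}=o(1)$.
\end{proof}

Fix such maps, and let $T\subseteq\Omega$ be any set with $|T|\le2k$. Let $T_j$
be the set of its vertices at node $j$. A vertex or a set is {\bf free} if it
avoids $T$. A node or a color is {\bf heavy} if more than $h$ vertices of $T$
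belong to it. There are at most $2k^{1/3}$ heavy nodes and at most $2k^{1/3}$
heavy colors. The next lemma shows that only the heavy nodes can obstruct a free
selection. This is where the width is used.

\begin{lemma}\label{complete}
Let $(J,L)$ be a task, let $J'$ be the set of non-heavy nodes of $J$, and let
$L'\subseteq L$ with $|L'|=t|J'|$. Then there is a free $(J',L')$-selection.
\end{lemma}

\begin{proof}
Both $J\setminus J'$ and $L\setminus L'$ have size $O(k^{1/3})$. Regard their
elements as used. We first use up the heavy colors by choosing at most
$2k^{1/3}$ pieces, so that only $O(k^{1/3})$ nodes and colors are used at any
time.

Let $c\in L'$ be an unused heavy color. By Lemma \ref{random}(a), at least
$\gamma k|U|/t\ge4k$ vertices of color $c$ lie at nodes of $J$. At most $2k$ of
them are in $T$, and $O(k^{1/3})$ lie at used nodes. So there is a free vertex
$(j,c,u)$ with $j\in J'$ unused. Take $b\in B$ containing $u$. Each vertex of $b$
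has at least $\gamma k-h$ free copies at $j$ with colors in $L$. Hence $(j,c,u)$
extends greedily to a free piece at $j$ in unused colors of $L'$.

Let $J''$ and $L''$ be the sets of nodes and colors that remain at the end. None
of them is heavy, and $|L''|=t|J''|$. Fix $b\in B$, and join
$(j,u)\in J''\times b$ to $c\in L''$ if $(j,c,u)$ is a free vertex of $\Omega$. It
remains to find a perfect matching in this bipartite graph. By Lemma
\ref{random}(a), its minimum degree is at least $\gamma k/t-o(k)$.

If there is no perfect matching, Hall's theorem gives nonempty sets
$X\subseteq J''\times b$ and $M\subseteq L''$ with no edge between them and with
$|X|+|M|>|L''|$. Both are then larger than the minimum degree. In particular
$|M|\ge h$. By Lemma \ref{random}(b), for all but $t\log^2k$ pairs $(j,u)\in X$
there are at least $\gamma h$ copies of $u$ at $j$ with colors in $M$. All these
copies are in $T$. Therefore $|T|\ge(\gamma k/t-o(k))\gamma h>2k$, a
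contradiction.
\end{proof}

Let $S_j$ be the set of those $u\in U$ that have fewer than $h$ free copies at
$j$. Call $j$ {\bf critical} if $S_j$ is a transversal of $B$.

\begin{lemma}\label{critical}
If $j$ is critical, then $|T_j|\ge k_j-o(k)$, so $j$ is heavy. Moreover, at least
one of the following holds.
\begin{enumerate}[(i)]
\item There are a free vertex $(j,c,u)$ and an edge $b\in B$ with
$b\cap S_j=\{u\}$.
\item $|T_j|\ge k_j$. If in addition the template is strong and $T$ meets $a^j$
for every $a\in A$, then $|T_j|\ge k_j+t-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|T_j|\ge|S_j|(k_j/s-1-h)$ and $|S_j|\ge s$. This gives the first
assertion, and it gives (ii) if $|S_j|>s$. So let $S_j$ be a minimum transversal
of $B$. If some $u\in S_j$ has a free copy at $j$, then (i) holds, because
$S_j\setminus\{u\}$ is not a transversal.

Otherwise $T_j$ contains all copies at $j$ of the vertices of $S_j$. There are
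exactly $k_j$ of these, as $S_j$ has one vertex in each $U_x$. Under the
additional assumptions in (ii), the vertices of $U$ with a copy in $T_j$ form a
transversal of $A$, and at least $t-1$ of them lie outside $S_j$.
\end{proof}

\subsection{Complete bipartite graphs}

\begin{thm}\label{bip}
$\cov(2,1,k)=\COV(2,1,k)=2k-1$ for every sufficiently large $k$.
\end{thm}

\begin{proof}
Use the bipartite setting with a strong template from Lemma \ref{wide}. Add
$k-t|N|<t$ {\em extra nodes}, built as in Construction \ref{blow} from the
trivial $(s,1)$-template, with $L_j=\emptyset$. Thus an extra node carries one
set $a^j$ of $k$ vertices, and its pieces are single vertices. The proof of
Lemma \ref{critical} uses neither the width nor Lemma \ref{random}, so that lemma
also applies to extra nodes, with their own template. Put $t_j=t$ for $j\in N$
and $t_j=1$ for extra nodes. Then $\sum_jt_j=k$.

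Let $F_1$ consist of the sets $a^j$ at all nodes. Let $F_2$ consist of all unions
of pieces, one at each node, in which each of the $k$ colors occurs once. These
hypergraphs are $k$-partite and cross-intersecting, and $\tau(F_1)=k$. By Lemma
\ref{dual}, it suffices to show that every transversal $T$ of $F_1$ with
$|T|\le2k-2$ misses an edge of $F_2$.

For such a $T$ we have $|T_j|\ge t_j$ at every node, and
\[
\sum_j(|T_j|-t_j)\le k-2 .
\]
Since every $k_j$ equals $k$, Lemma \ref{critical} shows that at most one node is
critical, and that this node satisfies (i). If it exists, take for it the edge
$b_j=b$ and the free copy of $u$ given by (i). For every other heavy or extra node
$j$, take an edge $b_j$ of its hypergraph $B$ that is disjoint from $S_j$.

We now need copies of the remaining $O(k^{1/3})$ vertices of the edges $b_j$.
Each of them has free copies at its node in at least $h$ colors. A greedy choice
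therefore gives free pieces at all heavy and extra nodes, with no color repeated.
Lemma \ref{complete}, applied to $T\cap\Omega$ and the unused colors, extends
these pieces to a free edge of $F_2$.
\end{proof}

\subsection{Complete graphs}

A classical way to build intersecting families is to take the whole of one block
together with a point from each of certain other blocks; see Erd\H os and
Lov\'asz \cite{EL} and Frankl, Ota and Tokushige \cite{FOT}. We follow this
pattern, with the sets $a^i$ in place of blocks and pieces in place of points.

\begin{thm}\label{ryser}
For every sufficiently large $k$ there is an intersecting $k$-partite hypergraph
$F$ with $\tau(F)=k$. Consequently $\cov(2,2,k)=\COV(2,2,k)=k$.
\end{thm}

\begin{proof}
Use the tournament setting with a template from Lemma \ref{wide} in which $A$ is
intersecting. An {\em edge of type $i$} is the union of a set $a^i$ and an
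$(N^+(i),L_i)$-selection. It has one vertex of each color. Let $F$ consist of the
edges of all types. Two edges of the same type meet because $A$ is intersecting.
If $j\in N^+(i)$, an edge of type $i$ contains a piece at $j$, so it meets every
edge of type $j$. Hence $F$ is intersecting.

Let $T\subseteq\Omega$ with $|T|\le k-1$. We must find a free edge. Call a node
$i$ {\em open} if $|T_i|<t$; then some $a^i$ is free. Call $i$ {\em good} if there
are free pieces at all its heavy out-neighbors whose color sets are pairwise
disjoint subsets of $L_i$. By Lemma \ref{complete}, it is enough to find an open
good node.

Call $i$ {\em typical} if, for every heavy node $j$ and every
$u\in U\setminus S_j$, at least $\gamma h$ free copies of $u$ at $j$ have colors in
$L_i$. Apply Lemma \ref{random}(b), for the value $0$, to the set of colors of
the free copies of $u$ at $j$. It shows that only $O(k^{1/3}\log^2k)=o(h)$ nodes
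are not typical.

A typical node with no critical out-neighbor is good. Indeed, at each heavy
out-neighbor $j$ we take an edge of $B$ disjoint from $S_j$, and we choose the
$O(k^{1/3})$ copies greedily. In the same way, if $j$ is the only critical node
and it satisfies Lemma \ref{critical}(i) with the vertex $(j,c,u)$, then every
typical in-neighbor $i$ of $j$ with $c\in L_i$ is good: we start the greedy choice
with $(j,c,u)$.

Each critical node holds at least $(0.4-o(1))k$ vertices of $T$, so there are at
most two critical nodes. This leaves four cases.

\smallskip
\noindent{\em Case 1: no node is critical.} All typical nodes are good. There are
at least $1.2\,k/t$ nodes, and at most $k/t$ are not open. So some node is open and
typical.

\smallskip
\noindent{\em Case 2: two nodes are critical.} At most $(0.2+o(1))k/t$ nodes are
not open. The critical nodes have $(0.3+o(1))k/t$ common out-neighbors. One of
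these is open and typical, and it has no critical out-neighbor.

\smallskip
\noindent{\em Case 3: only $j$ is critical, and it satisfies (i).} At most
$(0.6+o(1))k/t$ nodes are not open. Consider the out-neighbors of $j$ together
with its in-neighbors $i$ for which $c\in L_i$. By Lemma \ref{random}(c) these are
at least $(0.9-o(1))k/t$ nodes. One of them is open and typical, and hence good.

\smallskip
\noindent{\em Case 4: only $j$ is critical, and it satisfies (ii).} Now
\[
|T\setminus T_j|\le k-1-k_j=t|N^+(j)|-1,
\]
so some out-neighbor of $j$ is open. If $j$ is the only heavy node, this open node
has no heavy out-neighbor, so it is good. If there is another heavy node $j'$, then
$|T\setminus(T_j\cup T_{j'})|<t|N^+(j)|-h$. Hence at least $h/t-1$ out-neighbors of
$j$ are open. One of them is typical, and hence good.

\smallskip
Thus $\tau(F)\ge k$. Equality holds because every edge is a transversal, and Lemma
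\ref{dual} gives the second assertion.
\end{proof}

The union of $\nu$ disjoint copies of $F$ has matching number $\nu$ and
transversal number $k\nu$. So for all large $k$ the trivial inequality
$\tau\le k\nu$ for $k$-partite hypergraphs is sharp for every $\nu$.

\section{Results for complete $r$-uniform $(R,\ell)$-partite
hypergraphs}\label{hyper}

In this section $r\ge3$ and $1\le\ell\le r\le R\ell$, and the classes are denoted
by $V_1,\dots,V_R$.

\subsection{Lower bounds}

We adapt the constructions of \cite{KI,GK}, in which vertices are labeled by sets
of forbidden colors.

\begin{constr}\label{labels}
Let $q\ge1$ and $\ell q+r-\ell<k$. For each $q$-set $Q\subseteq[k]$, put into $V_1$
a vertex $v_Q$ with label $Q$. For each $Q$ and each $c\in Q$, add $r-1$ new
vertices with label $\{c\}$, placed in the classes so that they form an edge with
$v_Q$. This {\em special} edge gets color $c$. For each color $c$, also add a set
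$N_c$ of new vertices with empty label, $\ell$ in each class.

The labels on any edge contain at most $\ell q+r-\ell<k$ colors in total. Give each
non-special edge a color that occurs in none of its labels. If the edge has at
least $r-1$ vertices in $N_c$ and color $c$ is permitted, use $c$; as $r\ge3$,
there is at most one such $c$.

This coloring is spanning. A vertex sees the colors of its label on special edges,
and it sees any other color $c$ on an edge whose remaining vertices lie in $N_c$.
Each special edge is a whole monochromatic component.
\end{constr}

\begin{thm}\label{lower}
$\cov(r,R,\ell,k)\ge1+\lfloor\frac{k-r+\ell-1}{\ell}\rfloor$ and
$\COV(r,R,\ell,k)\ge\lceil k/\ell\rceil$.
\end{thm}

\begin{proof}
Write the bound in question as $q+1$; we may assume $q\ge1$. For the first bound,
use Construction \ref{labels} and suppose that $q$ components form a cover, $p$ of
them non-special. These $p$ components miss each $v_Q$ for which $Q$ contains all
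their colors. There are at least $\binom{k-p}{q-p}>q-p$ such vertices, and a
special edge contains only one $v_Q$. This is a contradiction.

For the second bound we have $\ell q<k$. Omit the vertices that were added to form
special edges, and give every edge a color outside its labels. The same count
applies, with one-vertex components in place of special edges.
\end{proof}

\subsection{Upper bounds}

Let $K$ be a $k$-colored complete $r$-uniform $(R,\ell)$-partite hypergraph. A
nonempty set is {\em admissible} if it has at most $r$ vertices, with at most
$\ell$ in each class. Such a set is contained in an edge. Let $\mu(e)$ be the set
of monochromatic components containing the set $e$, and let $g_p\ge1$ be the
minimum of $|\mu(e)|$ over admissible $p$-sets.

The next lemma is a form of the essential edge argument of \cite{KI,GK}. For
related bounds on multiply intersecting partite hypergraphs, see \cite{BDMS}.

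\begin{lemma}\label{essential}
Let $3\le p\le r$, let $e$ be an admissible $p$-set with $|\mu(e)|=g_p$, and put
$D_x=\mu(e-x)\setminus\mu(e)$ for $x\in e$. Then $\sum_{x\in e}|D_x|\le k-g_p$. If
a nonempty set $X\subseteq e$ meets every class that contains $\ell$ vertices of
$e$, then $c(K)\le1+\sum_{x\in X}|D_x|$. In particular,
\begin{equation}\label{ess}
c(K)\le1+\Bigl\lfloor\frac{k-g_p}{\ell}\Bigr\rfloor\qquad\text{if }p\ge\ell .
\end{equation}
\end{lemma}

\begin{proof}
The sets $\mu(e)$ and $D_x$ ($x\in e$) are pairwise disjoint. Since $p\ge3$, any
two components in their union intersect, so they have different colors. This gives
the first inequality.

Fix $C\in\mu(e)$. For each $v\notin e$ there is $x\in X$ such that $e-x+v$ is
admissible. Then $v$ lies in at least $g_p$ members of $\mu(e)\cup D_x$, and hence
in a member of $\{C\}\cup D_x$. This gives the second inequality. If $p\ge\ell$,
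there are $\ell$ pairwise disjoint choices of $X$, and \eqref{ess} follows.
\end{proof}

\begin{lemma}\label{drop}
If the coloring is spanning and $c(K)>1$, then $g_p>g_{p+1}$ for $2\le p<r$.
Hence $g_p\ge r-p+1$ for $2\le p\le r$.
\end{lemma}

\begin{proof}
Let $e$ attain $g_p$, and let $C\in\mu(e)$. A vertex outside $C$ lies in an edge
$f$ of the color of $C$, and $f\cap C=\emptyset$. Some class contains more vertices
of $f$ than of $e$. For a vertex $v\in f$ in this class, $e+v$ is admissible and
$\mu(e+v)\subseteq\mu(e)\setminus\{C\}$.
\end{proof}

\begin{thm}\label{upper}
$\COV(r,R,\ell,k)\le\lceil k/\ell\rceil$. If $\ell\ge2$ and $k\ge r-\ell+1$, then
$\cov(r,R,\ell,k)\le1+\lfloor\frac{k-r+\ell-1}{\ell}\rfloor$.
\end{thm}

\begin{proof}
The first bound is \eqref{ess} with $p=r$. For the second we may assume $c(K)>1$.
If $\ell\ge3$, use \eqref{ess} with $p=\ell$ and Lemma \ref{drop}.

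If $\ell=2$, apply Lemma \ref{essential} with $p=3$ and $e=\{x,y,z\}$, where $z$ is
the only vertex of $e$ in its class. Both $\{x\}$ and $\{y\}$ can serve as $X$, and
$D_z\ne\emptyset$ because $g_2>g_3$. So
$c(K)\le1+\lfloor(k-g_3-1)/2\rfloor\le1+\lfloor(k-r+1)/2\rfloor$.
\end{proof}

\subsection{The case $\ell=1$}

For $R=r$ the following theorem is due to \cite{GK,HL}. The proof below includes
that case. Its first step, Claim \ref{two}, extends an observation made for $r=3$
in \cite{HL}.

\begin{thm}\label{one}
$\cov(r,R,1,k)\le k-r+1$ for all $R\ge r\ge3$ and $k\ge r$.
\end{thm}

Let the coloring of $K$ be spanning, with $c(K)>1$. After discarding unused colors
we may assume that all $k$ colors occur. Put $g=g_3$ and $d=k-g-1$. By Lemma
\ref{drop}, $d\le k-r+1$. For $p=3$ the three sets $D_x$ of Lemma \ref{essential}
are nonempty, so $d\ge2$. Suppose for a contradiction that $c(K)>d$.

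A color {\em separates} a set of vertices if they lie in pairwise different
components of that color. Note that each component contains an edge, so it meets at
least three classes.

\begin{claim}\label{two}
No admissible triple is separated by two colors.
\end{claim}

\begin{proof}
Otherwise at most $k-2$ components contain two or more vertices of the triple.
Every vertex forms an admissible triple with two of its members, so it lies in at
least $g$ of these components. Discarding any $g-1$ of them leaves a cover of size
at most $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
First let $d=2$, so that $k=g+3\ge4$. As $g_2\ge k-2$, an admissible pair is
separated by at most two colors. Color $1$ has at least three components, so it
separates some admissible triple $e$. Any other color with no component containing
$e$ separates at least two of the three pairs in $e$. Hence there is at most one such
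color, and $|\mu(e)|\ge k-2\ge2$. Take two members of $\mu(e)$ and a vertex $w$
outside both. Color $1$ separates $w$ from at least two vertices of $e$, and one of
these is not in the class of $w$. This admissible pair is separated by three colors,
a contradiction.

Now let $d\ge3$. Arrange the vertices in a table whose rows are the components of
color $1$ and whose columns are the components of color $2$. Call three vertices a
{\em forbidden triple} if they lie in distinct rows, distinct columns and distinct
classes. By Claim \ref{two} there is no such triple. No three lines of the table
cover all vertices, so K\H onig's theorem gives vertices $v_1,\dots,v_4$ in distinct
rows and columns, say with $v_i$ in cell $(i,i)$. Choose them so that the largest
number of them in one class is as small as possible. They come from at most two
classes, so up to symmetry there are two cases.

\smallskip
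\noindent{\em Case 1: $v_2,v_3,v_4\in V_1$.} By our choice, cell $(2,2)$ contains
only vertices of $V_1$. Take $u$ in row $2$, outside $V_1$ and outside the class of
$v_1$. Take $u'$ in column $2$, outside $V_1$ and outside the class of $u$. Then $u$
and $u'$ lie in different rows and columns. So each $v_i\in V_1$ with $i\ne2$ lies in
the column of $u$ or in the row of $u'$. Thus $v_1\notin V_1$, and we may assume that
$u$ is in column $3$. Now $u,v_1,v_4$ is a forbidden triple.

\smallskip
\noindent{\em Case 2: $v_1,v_2\in V_1$ and $v_3,v_4\in V_2$.} A vertex outside
$V_1\cup V_2$ must share a line with each of $v_1,v_2$, or with each of $v_3,v_4$. So
it lies in one of the cells $(1,2)$, $(2,1)$, $(3,4)$, $(4,3)$. Every row contains
such a vertex, so each of these four cells $(i,j)$ contains a vertex
$w_{ij}\notin V_1\cup V_2$.

Take $u$ in row $1$, outside $V_1$ and outside the class of $w_{21}$. If
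$u\notin V_2$, then $u$ is in cell $(1,2)$ and $u,w_{21},v_3$ is forbidden. So
$u\in V_2$. If $u$ is not in column $2$, then $u$, $v_2$ and one of $w_{34},w_{43}$
form a forbidden triple. Hence cell $(1,2)$ contains the vertex $u\in V_2$. By
symmetry, cell $(3,4)$ contains a vertex $u'\in V_1$. Now $u,w_{21},u'$ is a
forbidden triple.
\end{proof}

Theorems \ref{bip}, \ref{ryser}, \ref{lower}, \ref{upper} and \ref{one} together
give the following.

\begin{thm}[Main theorem]\label{main}
There is a constant $k_0$ such that for all $k\ge k_0$,
\[
\cov(2,1,k)=\COV(2,1,k)=2k-1,\qquad \cov(2,2,k)=\COV(2,2,k)=k .
\]
If $r\ge3$ and $1\le\ell\le r\le R\ell$, then
\begin{align*}
\cov(r,R,\ell,k)&=1+\Bigl\lfloor\frac{k-r+\ell-1}{\ell}\Bigr\rfloor
&&\text{for all }k\ge r-\ell+1,\\
\COV(r,R,\ell,k)&=\Bigl\lceil\frac k\ell\Bigr\rceil&&\text{for all }k\ge1 .
\end{align*}
\end{thm}

\section{Open problems}

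The threshold $k_0$ cannot be removed, since the Gy\'arf\'as--Lehel conjecture and
the intersecting case of Ryser's conjecture both hold for $2\le k\le5$ (see
\cite{CFGLT}). Our value of $k_0$ is enormous, because Construction \ref{base} is
composed with itself a few hundred times. What is the smallest $k$ for which each
conjecture fails? Below the threshold, Theorem \ref{allk} leaves at most four
possible values for $\cov(2,1,k)$.

We have not determined $\cov(2,R,1,k)$ for $R\ge3$, which is the case of complete
multipartite graphs. The upper bound $2k-1$ still holds. Is it attained for every
fixed $R$ once $k$ is large enough?

\end{document}
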